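\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\title{Right-angled polyhedra with exotic $4$-manifolds at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a convex cocompact hyperbolic $5$-manifold that is homeomorphic to the product of a closed aspherical $4$-manifold with an interval, but whose two conformal boundary components are not diffeomorphic. This happens in no other dimension. The example comes from a general result: a closed connected $3$-manifold is the nerve of a convex cocompact right-angled reflection group in dimension~$5$ if and only if it embeds smoothly in the $4$-sphere.
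\end{abstract}

\maketitle

A discrete subgroup $\Gamma<\Isom(\HH^d)$ divides the sphere at infinity $\Sph^{d-1}$ into the \emph{limit set}, where the orbits of $\Gamma$ in $\HH^d$ accumulate, and the complementary \emph{domain of discontinuity} $\Omega$. If $\Gamma$ is torsion-free, then $M_\Gamma:=\Gamma\bs(\HH^d\cup\Omega)$ is a smooth manifold with hyperbolic interior and conformally flat boundary, and $\Gamma$ is \emph{convex cocompact} when $M_\Gamma$ is compact. A group with torsion is convex cocompact if it has such a subgroup of finite index. Suppose moreover that $\Omega$ consists of two contractible $\Gamma$-invariant components. For $d=3$, this says that $\Gamma$ is quasi-Fuchsian, and $M_\Gamma$ is then the product of a closed surface with an interval. One would like to know how much of this picture survives in higher dimensions. We show that for $d=5$ the two ends of $M_\Gamma$ need not even be the same smooth manifold.

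\begin{theorem}\label{main}
There is a convex cocompact right-angled reflection group $W<\Isom(\HH^5)$ whose domain of discontinuity consists of two contractible $W$-invariant components $\Omega_+$ and $\Omega_-$, and which has the following properties.
\begin{enumerate}
\item\label{one} For every torsion-free finite-index subgroup $\Gamma<W$, the manifold $M_\Gamma$ is homeomorphic to $(\Gamma\bs\Omega_-)\times[-1,1]$, but is not diffeomorphic to the product of any closed $4$-manifold with an interval.
\item\label{two} For some such $\Gamma$, the closed aspherical conformally flat $4$-manifolds $\Gamma\bs\Omega_+$ and $\Gamma\bs\Omega_-$ are homeomorphic but not diffeomorphic.
\item\label{three} Neither $\Omega_+$ nor $\Omega_-$ is simply connected at infinity. The limit set of $W$ is a homology $3$-manifold with the \v{C}ech cohomology of $S^3$, but is not homeomorphic to $S^3$.
\end{enumerate}
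\end{theorem}

Dimension $5$ is the only one in which (\ref{two}) can occur. Indeed, in the situation of the first paragraph, $M_\Gamma$ is an $h$-cobordism. For $d\geq 6$ it is a smooth product, by the $s$-cobordism theorem and the vanishing of the Whitehead group of $\Gamma$~\cite{BLR}. For $d\leq 4$ its two ends are diffeomorphic, because closed aspherical manifolds of dimension at most $3$ are determined by their fundamental groups. Note also that, by (\ref{three}), the manifolds in (\ref{two}) are not homotopy equivalent to any closed Riemannian manifold of nonpositive curvature.

By a \emph{right-angled reflection group} we mean the group generated by the reflections in the facets of a finite-sided hyperbolic polyhedron any two of whose facets are orthogonal or disjoint. Its \emph{nerve} is the simplicial complex whose simplices are the nonempty sets of pairwise orthogonal facets. We deduce Theorem~\ref{main} from the construction behind the next result. It says that Davis's reflection trick~\cite{Davis83} can be carried out with round spheres on the two sides of any hypersurface in $\Sph^4$.

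\begin{theorem}\label{nerve}
A closed connected $3$-manifold is homeomorphic to the nerve of a convex cocompact right-angled reflection group in $\Isom(\HH^5)$ if and only if it embeds smoothly in $S^4$. Given an embedding, with complementary regions $C_+$ and $C_-$, the polyhedron can be chosen to meet the sphere at infinity in two components that, after rounding corners, are diffeomorphic to $C_+$ and $C_-$.
\end{theorem}

Our starting point is a note of Douba~\cite{Douba}, who found convex cocompact right-angled reflection groups in $\Isom(\HH^5)$ that have limit set a topological $3$-sphere and are not virtually isomorphic to lattices. Earlier examples, not right angled, are due to Lee--Marquis~\cite{LM}, and the idea goes back to Gromov--Thurston~\cite[\S3.7]{GT}. In all these examples the nerve is a sphere. Przytycki--\'Swi\k{a}tkowski~\cite{PS} showed that every closed $3$-manifold is the nerve of an abstract Gromov-hyperbolic right-angled Coxeter group. Douba--Lee--Marquis--Ruffoni~\cite{DLMR} made such groups act convex cocompactly on hyperbolic spaces whose dimension depends on the triangulation. They thereby answered a question of Kapovich~\cite[Q.~9.4]{KapSurvey} on limit sets that are cohomology spheres without being spheres. Theorem~\ref{main}(\ref{three}) gives such a limit set in codimension one, and in the least possible ambient dimension. Certain $2$-dimensional nerves were realized in $\HH^5$ by Ma--Yoon--Zheng~\cite{MYZ}. In dimension $4$, Apanasov--Tetenov~\cite{AT} found hyperbolic homology cobordisms that are not products, but there the obstruction is homotopical.

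On the side of $4$-manifolds, the first exotic pairs of closed aspherical manifolds were constructed by Davis--Hayden--Huang--Ruberman--Sunukjian~\cite{DHHRS}, who applied the reflection trick to manifolds built from the Akbulut cork. Their fundamental groups contain $\Z^2$, and so cannot be convex cocompact. We borrow from them the use of the adjunction inequality in an infinite cover, and Lemma~\ref{cork} below is a higher-genus version of their obstruction. To our knowledge, no exotic pair of closed aspherical conformally flat $4$-manifolds was known before, let alone one uniformized by a single Kleinian group.

The idea of making a submanifold cubical and then covering it with round balls appears in work of Kapovich~\cite{Kap04} and of Boege--Hinojosa--Verjovsky~\cite{BHV09}. What is new here is that we transplant the cubical grid into the tiling of $\HH^4$ by right-angled $120$-cells, and take the balls from Bugaenko's arithmetic lattice~\cite{Bugaenko}, which also appears in~\cite{Douba}. Galois conjugation then forces all angles to be right, and one inequality controls the nerve.

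We fix some conventions. The compact sets that we cut and paste are semialgebraic, so they carry canonical PL structures~\cite{SY}. A PL $4$-manifold has a unique smoothing, and its locally flat submanifolds can be smoothed. We therefore pass freely between the smooth and PL categories, and write $\cong$ for equivalence in either. The topological category enters only through Freedman's theorem.

We also use the following standard facts; see~\cite{Vinberg} and~\cite[Thm.~4.7]{DH}. Let $S$ be a finite set of unit spacelike vectors in $\R^{5,1}$ such that $\langle v,w\rangle=0$ or $\langle v,w\rangle<-1$ for distinct $v,w\in S$. Suppose that
\[
Q=\{x\in\HH^5\cup\Sph^4 : \langle x,v\rangle\leq 0\text{ for all }v\in S\}
\]
has nonempty interior. Then the reflections in the hyperplanes $v^\perp$ generate a convex cocompact right-angled reflection group $W$, and all such groups arise this way. The group $W$ is the right-angled Coxeter group on $S$ in which two generators commute exactly when they are orthogonal, and $Q$ is a strict fundamental domain for its action on $\HH^5\cup\Omega$. For a simplex $\sigma\subset S$ of the nerve, the face $F_\sigma:=Q\cap\sigma^\perp$ is a compact convex set of dimension $5-|\sigma|$ in the Klein model. For $J\subset S$, we write $W_J$ for the subgroup generated by $J$; it is a retract of $W$. The commutator subgroup $[W,W]$ is torsion-free and has finite index.

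Three lemmas will be needed. A statement close to the first can be found in~\cite{BHV11}.

\begin{lemma}\label{cubical}
Let $\Sigma\subset\R^4\subset S^4$ be a closed connected smooth hypersurface and $\mu\subset\Sigma$ a knot. Then $(S^4,\Sigma,\mu)\cong(S^4,\Sigma',\mu')$, where $\Sigma'$ and $\mu'$ are subcomplexes of the integer grid of $\R^4$.
\end{lemma}

\begin{proof}
Let $C$ be the compact region bounded by $\Sigma$, and $\rho$ the signed distance to $\Sigma$, negative in $C$. Dilate $\Sigma$ by a large factor. Let $C'$ be the closed $\ell^\infty$-neighborhood of radius $\frac13$ of the union of the grid cubes whose centers lie in $C$. Then $\partial C'$ lies in a collar of $\Sigma$, on which $\nabla\rho$ is nearly constant at unit scale.

The set $C'$ is a union of boxes $\prod_i[a_i-\frac13,a_i+\frac43]$ with $a_i\in\Z$, and left and right endpoints of these intervals are distinct mod $1$. So near any $y\in\partial C'$, and for each $i$, the set $C'$ is carried into itself by small translations in at least one of the directions $\pm e_i$. Now choose $i$ with $|\partial_i\rho(y)|\geq\frac12$, say $\partial_i\rho(y)>0$. If a cube near $y$ has its center in $C$, then so does its translate by $-e_i$. Hence, for this $i$, we may take the direction $-e_i$. Thus $C'$ is carried into itself near $y$ by all small vectors in some closed orthant containing $-e_i$.

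It follows that $\partial C'$ is locally a PL graph in every direction interior to this orthant, and some of these directions decrease $\rho$. The condition that all vectors close to a given one push $C'$ into itself near $y$ is open and convex. A partition of unity therefore gives a smooth vector field on the collar that decreases $\rho$ and satisfies this condition along $\partial C'$. Each flow line crosses each of $\Sigma$ and $\partial C'$ exactly once, and sliding along flow lines gives a piecewise smooth isotopy between them. Rescale so that $\partial C'$ is a subcomplex of the grid. Finally, make $\mu$ transverse to the $2$-skeleton of $\partial C'$. After refining the grid and rescaling again, one can isotope $\mu$ to a lattice path, cube by cube.
\end{proof}

\begin{lemma}\label{cork}
There is a decomposition $S^4=C_+\cup_\Sigma C_-$ into smooth contractible manifolds, with $\Sigma$ not simply connected, and a knot $\mu\subset\Sigma$ with the following properties.
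\begin{enumerate}
\item[(a)] The knot $\mu$ bounds a smooth disc in $C_-$.
\item[(b)] Let $F^\circ$ be a compact connected oriented surface of genus $g\geq1$ with one boundary circle, and let $X$ be obtained by attaching $F^\circ\times D^2$ to $C_+$ along $\mu$ with the Seifert framing. Then no generator of $H_2(X)\simeq\Z$ is represented by a smoothly embedded closed connected surface of genus $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_1\cup K_2\subset S^3$ be the symmetric link that defines the Akbulut cork~\cite{Akbulut}. Its components are unknotted and have linking number one. Write $S^4=B_1\cup_{S^3}B_2$, and let $N_i\subset B_i$ be a tubular neighborhood of the standard disc bounded by $K_i$. Put
\[
C_+=\overline{B_1-N_1}\cup N_2,\qquad C_-=\overline{B_2-N_2}\cup N_1 .
\]
Each of these is a copy of the cork, a contractible manifold whose boundary is not simply connected. Let $\mu$ be a meridian of $K_1$. It bounds the cocore of the $2$-handle $N_1$ of $C_-$, which gives (a).

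Akbulut--Matveyev~\cite{AM} showed that $C_+$ is a Stein domain, and that $\mu$ has a Legendrian representative whose Thurston--Bennequin number, measured against the Seifert framing, is $0$. Let $\mu_g$ be its Legendrian connected sum with a positive $(2,2g+1)$ torus knot having $\mathrm{tb}=2g-1$. Then $\mathrm{tb}(\mu_g)=2g$. Stabilizing $2g-1$ times, always with the same suitably chosen sign, we reach $\mathrm{tb}=1$ and $|\mathrm{rot}|\geq 2g-1$. So the manifold $Z$ obtained from $C_+$ by attaching a $0$-framed $2$-handle along $\mu_g$ is Stein, and a generator $z$ of $H_2(Z)$ satisfies $z\cdot z=0$ and $|\langle c_1(Z),z\rangle|\geq 2g-1$; see~\cite[Ch.~11]{GS}. By the adjunction inequality for Stein domains~\cite{LiM}, a closed connected surface of genus $h$ representing $z$ satisfies $2h-2\geq 2g-1$. Hence $h>g$.

There is a genus-$g$ cobordism from $\mu$ to $\mu_g$ in a collar of $\Sigma$. Cap it with the core of the $2$-handle and thicken the resulting surface. This embeds $X$ in $Z$; the framing is the Seifert framing because $z\cdot z=0$. The embedding is an isomorphism on $H_2$, and (b) follows.
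\end{proof}

\begin{lemma}\label{separate}
Let $W$ be a right-angled Coxeter group on a finite set $S$, let $J\subset S$, and let $H<[W,W]$ be a finitely generated subgroup that is not conjugate into $W_J$. Then there is a finite quotient of $W$ in which the image of $H$ is not conjugate into that of $W_J$.
\end{lemma}

\begin{proof}
Choose $T\supset J$ minimal such that $H$ is conjugate into $W_T$. After conjugating $H$ and composing with the retraction onto $W_T$, we may assume $T=S$. Pick $s\in S-J$, and write $W=G_1*_{G_0}(G_0\times\langle s\rangle)$, where $G_1=W_{S-\{s\}}$ and $G_0$ is generated by the elements of $S-\{s\}$ that commute with $s$. By minimality, $H$ is not conjugate into $G_1$. Nor is it conjugate into $G_0\times\langle s\rangle$, since this group meets $[W,W]$ inside $G_0$. As $H$ is finitely generated, some $h\in H$ acts on the Bass--Serre tree without a fixed point. Thus $h$ is conjugate to $a_1s\cdots a_ms$ with $m\geq1$ and $a_i\in G_1-G_0$.

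Since $G_0$ is a retract of the residually finite group $G_1$, there is a finite quotient $\overline{G}_1$ in which no $a_i$ lies in the image $\overline{G}_0$ of $G_0$. Then $h$ has infinite order in the virtually free quotient $\overline{G}_1*_{\overline{G}_0}(\overline{G}_0\times\langle s\rangle)$ of $W$. So $h$ has order greater than $|\overline{G}_1|$ in some further finite quotient. There, $h$ is not conjugate into the image of $G_1$, which contains that of $W_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nerve}]
Let $\varphi$ be the golden ratio, and model $\HH^5$ on the form
\[
\langle x,x\rangle=-\varphi x_0^2+x_1^2+\dots+x_5^2,
\]
with standard basis $e_0,\dots,e_5$. A \emph{root} is a vector $v\in\Z[\varphi]^6$ with $\langle v,v\rangle=1$, and its \emph{mirror} is the hyperplane $v^\perp$. The Galois conjugate of our form is positive definite. Hence the mirrors form a locally finite family, and for roots $v\neq\pm w$, the conjugate of $\langle v,w\rangle$ lies in $(-1,1)$. A nonzero element of $\Z[\varphi]$ with this property has absolute value at least $\varphi$. Thus
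\begin{equation}\label{gap}
\langle v,w\rangle=0\quad\text{or}\quad|\langle v,w\rangle|\geq\varphi .
\end{equation}
In other words, distinct mirrors are orthogonal or at distance at least $\arcosh\varphi$.

Put $e=e_5$ and $\Pi=e^\perp$. The reflections in the vectors
\[
\varphi^{-1}e_0+\varphi e_1,\quad e_2-e_1,\quad e_3-e_2,\quad e_4-e_3,\quad -e_4
\]
preserve $\Z[\varphi]^6$, and act on $\Pi$ as the simplex group $[5,3,3,4]$; see~\cite{Bugaenko}. This is the symmetry group of a tiling of $\Pi$ by right-angled $120$-cells. It permutes transitively the hyperplanes of the tiling, which we call \emph{walls}, and one of these lies in $e_4^\perp$. So all walls are traces of mirrors. No other mirror crosses $\Pi$. Indeed, by \eqref{gap} such a mirror would miss the vertices and cross some edge perpendicularly. Edges have length $\arcosh\varphi$, so it would be too close to the walls at the ends of that edge.

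Exchanging $x_4$ and $x_5$, we see that every mirror orthogonal to $\Pi$ is likewise cut by the other mirrors into compact cells. We record a consequence.
\begin{itemize}
\item[$(*)$] \emph{Suppose a ray leaves a mirror $H$ orthogonally, and lies in $\Pi$ or in a mirror orthogonal to $\Pi$. Then it crosses mirrors at arbitrarily large distance from $H$.}
\end{itemize}
Indeed, the cells are compact, so the ray crosses infinitely many mirrors transversely after leaving $H$. None of these is orthogonal to $H$. By \eqref{gap}, each projects orthogonally onto a ball of uniformly bounded radius in $H$, and this ball contains the origin of the ray. Those within a given distance of $H$ therefore meet a fixed compact set, and are finite in number.

Our first step is to find large cubical grids in the tiling. The convex sets used for this are the coarse convex hulls of~\cite[\S3.1]{ALR} and~\cite{Douba}.

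\begin{proposition}\label{grid}
For every integer $m\geq1$, there is a PL embedding $[-m,m]^4\to\Pi$ that maps each cell of the integer grid onto a subcomplex of the tiling.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{grid}]
For $0\leq j\leq4$, let $\HH^j\subset\Pi$ be the subspace $x_{j+1}=\dots=x_5=0$, with its induced tiling. We embed $[-m,m]^j$ in $\HH^j$ by induction on $j$, the case $j=0$ being trivial. Let $I\subset\HH^{j-1}$ be the image of $[-m,m]^{j-1}$. In the Klein model, the orthogonal projection $\pi\colon\HH^j\to\HH^{j-1}$ is linear. Each wall of $\HH^{j-1}$ extends to an orthogonal wall of $\HH^j$, so the preimage under $\pi$ of a subcomplex is a subcomplex.

For $t>0$, let $N(t)$ be the intersection of all half-spaces of the tiling of $\HH^j$ that contain the $t$-neighborhood of $\HH^{j-1}$. This is a convex subcomplex, and by $(*)$ it meets each fiber of $\pi$ in a compact segment. Its boundary thus consists of the graphs of two PL functions on $\HH^{j-1}$, one positive and one negative. Taking $t_1\ll\dots\ll t_m$, we obtain PL functions
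\[
h_{-m}<\dots<h_0=0<\dots<h_m
\]
on $I$. Over any subcomplex of $I$, their graphs and the regions between consecutive graphs are subcomplexes.

Triangulate $I$ so that the images of the grid cells are unions of simplices and all the $h_k$ are affine on each simplex. The graphs then cut the region between $h_{-m}$ and $h_m$ into a complex of convex cells, isomorphic to the product of this triangulation with the subdivided interval $[-m,m]$. An isomorphism of convex cell complexes is realized by a PL homeomorphism, which completes the induction.
\end{proof}

Next we cover subcomplexes of the tiling with balls. Identify $\Pi$ conformally with an open hemisphere of $\Sph^4$ by $x\mapsto x+e$. Call a root $v$ \emph{small} if
\[
v=\frac{c_v+(\cosh r_v)e}{\sinh r_v}\qquad\text{with } c_v\in\Pi,\quad r_v>0,\quad \sinh^2r_v<\varphi^{-1}.
\]
The mirrors of small roots are exactly those on the positive side of $\Pi$ at distance greater than $\arcosh\varphi$ from it. The half-space $\langle\,\cdot\,,v\rangle>0$ meets $\Sph^4$ in the open metric ball $B_v\subset\Pi$ of center $c_v$ and radius $r_v$. If $v,w$ are small and $u$ is a root orthogonal to $e$, then
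\[
\langle v,w\rangle=\frac{\cosh r_v\cosh r_w-\cosh d(c_v,c_w)}{\sinh r_v\sinh r_w},\qquad
|\langle v,u\rangle|=\frac{\sinh d(c_v,u^\perp)}{\sinh r_v}.
\]
Together with \eqref{gap}, these formulas give the following.
\begin{enumerate}
\item[(i)] Two small balls are nested, are orthogonal, or have disjoint closures. Orthogonal balls do not contain each other's centers.
\item[(ii)] A wall that meets $\overline{B}_v$ passes through $c_v$. Consequently, a closed cell of the tiling that meets $\overline{B}_v$ contains $c_v$.
\item[(iii)] If $\langle v,w\rangle=0$ and $r_v\leq r_w$, then every wall through $c_v$ passes through $c_w$.
\end{enumerate}
Only (iii) needs comment. Suppose the wall in $u^\perp$ contains $c_v$ but not $c_w$, and put $s=\sinh^2r_w$. Then
\[
\varphi^2s\leq\sinh^2d(c_w,u^\perp)\leq\sinh^2d(c_v,c_w)=\cosh^2r_v\cosh^2r_w-1\leq 2s+s^2 .
\]
So $s\geq\varphi^2-2=\varphi^{-1}$, contradicting the smallness of $w$.

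The mirror of any small ball containing $B_v$ meets the segment from $c_v$ to the nearest point of $v^\perp$. So there are finitely many such balls, and every small ball lies in a maximal one. By $(*)$, the maximal small balls cover the $3$-skeleton of the tiling.

Now let $K$ be a finite subcomplex of the $3$-skeleton, and let $S=S(K)$ be the set of small roots whose balls are maximal and centered on $K$. By (ii), these balls cover $K$. Finitely many of them suffice to do so, and by (i) there can be no others. So $S$ is finite, and distinct $v,w\in S$ satisfy $\langle v,w\rangle=0$ or $\langle v,w\rangle\leq-\varphi$. The associated polyhedron $Q$ contains $\Pi$ in its interior. We thus have a convex cocompact right-angled reflection group, whose nerve we call $L$.

Put $B=\bigcup_{v\in S}B_v$, so that $Q\cap\Sph^4=\Sph^4-B$. The point $x\cosh t+e\sinh t$, for $x\in\Pi$, lies on the nonpositive side of $v^\perp$ exactly when $\tanh t\leq\ell_v(x)$, where $\ell_v(x)=-\langle x,c_v\rangle/\cosh r_v$. Hence orthogonal projection to $\Pi$ maps the union of the facets of $Q$ homeomorphically onto $\overline{B}$. It maps the face $F_\sigma$ onto the compact convex set
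\[
P_\sigma=\Big\{x\in\Pi:\ \ell_v(x)=\min_{w\in S}\ell_w(x)\leq1\ \text{ for all }v\in\sigma\Big\}.
\]
The relative boundary $\partial P_\sigma$ is the union of $P_\sigma-B$ and the $P_\tau$ with $\tau\supsetneq\sigma$. Put $E_\sigma=K\cap P_\sigma$.

\begin{proposition}\label{balls}
There are points $o_\sigma$, depending only on the set of roots $\sigma$, that are the vertices of a geodesic triangulation of $K$ isomorphic to the barycentric subdivision of $L$. In this triangulation, $E_\sigma$ is the dual cone of $\sigma$.

If $K=\Sigma$ is a closed connected $3$-manifold, then there is moreover a PL homeomorphism $\Sigma\times[-1,1]\to\overline{B}$ that is the identity on $\Sigma\times\{0\}$, maps each $E_\sigma\times[-1,1]$ onto $P_\sigma$, and maps $\Sigma\times\{\pm1\}$ onto $\overline{B}-B$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{balls}]
For a simplex $\sigma$ of $L$, consider the vector
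\[
y_\sigma=-e+\sum_{v\in\sigma}\langle v,e\rangle v .
\]
It is timelike and orthogonal to $\sigma$, and $\langle y_\sigma,w\rangle<0$ for $w\in S-\sigma$. So it defines a point in the relative interior of $F_\sigma$. Its projection $o_\sigma\in\Pi$ lies in the relative interior of $P_\sigma$, and is a positive combination of the centers $c_v$ for $v\in\sigma$.

Choose $v\in\sigma$ with $r_v$ least. By (ii) and (iii), every wall that meets $\overline{B}_v$ passes through all these centers, and hence through $o_\sigma$. The set $K\cap\overline{B}_v$, which contains $c_v$, is therefore a geodesic cone with apex $o_\sigma$. Since $P_\sigma\subset\overline{B}_v$ is convex, $E_\sigma$ is the cone from $o_\sigma$ over $K\cap\partial P_\sigma$. Since $K\subset B$, we have $K\cap\partial P_\sigma=\bigcup_{\tau\supsetneq\sigma}E_\tau$. The first statement follows by downward induction on $|\sigma|$.

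Now let $K=\Sigma$. Then $L$ triangulates a closed $3$-manifold, so $E_\sigma$ is a ball of dimension $4-|\sigma|$. We construct homeomorphisms $E_\sigma\times[-1,1]\to P_\sigma$ that are the identity on $E_\sigma\times\{0\}$, and are compatible with inclusions up to reversing the interval. Again we use downward induction. If $|\sigma|=4$, then $P_\sigma$ is a segment and $E_\sigma$ is an interior point of it. If $|\sigma|<4$, then by induction $\bigcup_{\tau\supsetneq\sigma}P_\tau$ is an interval bundle over the sphere $\partial E_\sigma$. It lies in the sphere $\partial P_\sigma$, whose dimension is one greater than that of $\partial E_\sigma$ and at most $3$. The bundle is therefore trivial, and by the Schoenflies theorem in these dimensions, the closure of its complement is a pair of balls. We obtain a homeomorphism $\partial(E_\sigma\times[-1,1])\to\partial P_\sigma$, which we extend by coning from $o_\sigma$.

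This exhibits $\overline{B}$ as an interval bundle with zero section $\Sigma$ and boundary $\overline{B}-B$. The bundle is trivial because $\Sigma$ separates $\Sph^4$.
\end{proof}

Let $\Sigma\subset S^4$ be a closed connected smooth hypersurface, with sides $C_\pm$. Any PL embedding of a $4$-cube in the $4$-sphere is standard. So by Lemma~\ref{cubical} and Proposition~\ref{grid}, we may take $\Sigma\subset\Sph^4$ to be a subcomplex of the tiling of $\Pi$. By Proposition~\ref{balls}, the nerve of $S(\Sigma)$ is homeomorphic to $\Sigma$, and $B$ is an open bicollar of $\Sigma$. Hence $Q\cap\Sph^4$ has two components $D_\pm\cong C_\pm$, as required.

Conversely, suppose the nerve $L$ of some convex cocompact right-angled reflection group in $\Isom(\HH^5)$ is a closed $3$-manifold. For $|\sigma|=4$, the face $F_\sigma$ is a geodesic together with its two endpoints. The induction in the second half of the proof of Proposition~\ref{balls}, applied to the faces $F_\sigma$, shows that the union of the facets of $Q$ is an interval bundle over $L$. Its zero section is a locally flat PL copy of $L$ in $\partial Q\cong S^4$, and can be smoothed.
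\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Sigma$, $C_\pm$ and $\mu$ be as in Lemma~\ref{cork}. As above, we may take both $\Sigma$ and $\mu$ to be subcomplexes of the tiling of $\Pi$. Put $S=S(\Sigma)$, and keep the notation of the preceding proof. Let $W$ be the associated reflection group, and $\Omega_\pm=W\cdot D_\pm$. We have $\partial D_\pm=\Sigma\times\{\pm1\}$, and the faces of $D_\pm$ are the dual cells $E_\sigma\times\{\pm1\}$.

The sets $\Omega_\pm$ are thus the manifolds that Davis's construction produces from the contractible manifolds $C_\pm$ and the flag triangulation $L$ of their boundary. They are contractible, and since $\Sigma$ is not simply connected, they are not simply connected at infinity~\cite{Davis83}, \cite[Ch.~8--10]{DavisBook}. The limit set of $W$ is homeomorphic to its Gromov boundary. By Bestvina--Mess~\cite{BM}, it is a homology $3$-manifold with the \v{C}ech cohomology of $S^3$. It is not $S^3$, as $W$ would then be simply connected at infinity. This proves (\ref{three}).

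The polyhedron $Q$ is a $5$-ball with boundary $D_-\cup(\Sigma\times[-1,1])\cup D_+$. It is therefore a simply connected relative $h$-cobordism from $D_-$ to $D_+$. By Freedman's theorem~\cite[Thm.~7.1A]{FQ}, the product structure on $\Sigma\times[-1,1]$ extends to a homeomorphism $Q\to D_-\times[-1,1]$. This sends each facet $F_v$ to $E_v\times[-1,1]$, and so extends to a $W$-equivariant homeomorphism
\[
\HH^5\cup\Omega_+\cup\Omega_-\longrightarrow\Omega_-\times[-1,1].
\]
This proves the topological assertions in (\ref{one}) and (\ref{two}).

We turn to the smooth assertions. Let $J=S(\mu)\subset S$. By Proposition~\ref{balls}, applied to both $\mu$ and $\Sigma$, the set $J$ spans a full subcomplex of $L$ that is identified with $\mu$. It is a cycle, of length $k\geq5$ because $L$ is flag and $W$ contains no $\Z^2$. So $W_J$ is the reflection group of a right-angled $k$-gon, and $[W_J,W_J]$ is the fundamental group of a closed orientable surface of genus at least $2$.

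\begin{proposition}\label{genus}
Let $\Theta<[W_J,W_J]$ be a finite-index subgroup, of genus $g$. A generator of $H_2(\Theta\bs\Omega_-)\simeq\Z$ is represented by a smoothly embedded closed connected surface of genus $g$, but no generator of $H_2(\Theta\bs\Omega_+)\simeq\Z$ is. In particular, $\Theta\bs\Omega_+$ and $\Theta\bs\Omega_-$ are not diffeomorphic.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{genus}]
The set $\nu=\bigcup_{v\in J}\overline{B}_v$ is a necklace of round balls, so $\nu\cong S^1\times D^3$. The closure $D_J$ of its complement is a fundamental domain for $W_J$ on its own domain of discontinuity. The $k$ spheres $\partial B_v\cap\partial B_w$, for consecutive $v,w\in J$, cut $\partial\nu$ into the facets of $D_J$.

The necklace meets $D_-$ in the solid torus $U=\bigcup_{v\in J}E_v\times\{-1\}$, whose core is $\mu\times\{-1\}$. This core crosses each of the $k$ spheres once. By the light bulb theorem, $(\nu,U)\cong S^1\times(D^3,D^2)$, where $D^2$ is a hemisphere of $\partial D^3$. So $T:=\overline{\partial\nu-U}$ is also a solid torus. Each of the $k$ spheres meets $U$ in a meridian disc, and hence also meets $T$ in one.

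By Lemma~\ref{cork}(a), the manifold $D_-$ contains a copy of $\Delta\times D^2$, with $\Delta$ a disc, that meets $\partial D_-$ in $\partial\Delta\times D^2=U$. We may take the $k$ meridian discs of $U$ to be fibers, and so view $\Delta$ as a $k$-gon. Then $W_J\cdot(\Delta\times D^2)=\widetilde\Delta\times D^2\subset\Omega_-$, where $\widetilde\Delta$ is the plane tiled by copies of $\Delta$. The surface $F=\Theta\bs\widetilde\Delta$ has genus $g$, and is embedded in $\Theta\bs\Omega_-$. The embedding is a homotopy equivalence because $\Omega_-$ is contractible. This proves the first claim.

For the second, consider the subsets
\[
A'=\overline{D_J-D_-}\quad\subset\quad A=\overline{D_J-(\Delta\times D^2)}
\]
of $D_J$. Both meet $\partial\nu$ exactly in $T$.

The union $\nu\cup(\Delta\times D^2)$ is a $4$-ball, since the $2$-handle $\Delta\times D^2$ cancels the $1$-handle of $\nu$. Its complement $A$ is therefore a $4$-ball too, and $\partial A$ is the union of the solid tori $T$ and $\Delta\times\partial D^2$. Hence $(A,T)\cong(\Delta\times D^2,\partial\Delta\times D^2)$, and we may again take the $k$ meridian discs to be fibers. It follows that $W_J\cdot A\cong\widetilde\Delta\times D^2$ equivariantly, and that $\Theta\bs(W_J\cdot A)\cong F\times D^2$.

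On the other hand, $A'$ is obtained from $\overline{\Sph^4-D_-}\cong C_+$ by removing $\nu$. By our description of $(\nu,U)$, this merely pushes in the boundary along $U$. So $A'\cong C_+$, with $T$ corresponding to a tubular neighborhood of $\mu$.

Let $X\subset F\times D^2$ be obtained by replacing one of the copies of $A$ by $A'$. Then $X$ is the result of attaching $F^\circ\times D^2$ to $C_+$ along $\mu$, where $F^\circ$ is $F$ with one polygon removed. The inclusion $X\subset F\times D^2$ is a homotopy equivalence, since $A$ and $A'$ are contractible. The intersection form of $F\times D^2$ vanishes, so the attaching framing is the Seifert framing.

Now $\Omega_+$ is $W_J$-invariant, lies in the domain of discontinuity of $W_J$, and misses $D_-$. So $\Omega_+\subset W_J\cdot A'$, and
\[
\Theta\bs\Omega_+\subset X\subset F\times D^2 .
\]
The composite inclusion is a homotopy equivalence, because $\Omega_+$ and $W_J\cdot A$ are contractible. Hence so is the first inclusion. A genus-$g$ surface generating $H_2(\Theta\bs\Omega_+)$ would thus generate $H_2(X)$, contradicting Lemma~\ref{cork}(b).
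\end{proof}

Let $\Gamma<W$ be torsion-free of finite index. If $M_\Gamma$ were a smooth product, then so would be its cover corresponding to $\Theta=\Gamma\cap[W_J,W_J]$. The two boundary components $\Theta\bs\Omega_\pm$ of that cover would be diffeomorphic, contradicting Proposition~\ref{genus}. This proves (\ref{one}).

For (\ref{two}), we must also exclude diffeomorphisms that act nontrivially on the fundamental group. From now on, let $\Theta=[W_J,W_J]$, which is the intersection of $W_J$ with $[W,W]$. A torsion-free Gromov-hyperbolic group contains only finitely many conjugacy classes of subgroups isomorphic to a given closed surface group~\cite[Thm.~7.1]{RS}. Apply this to $[W,W]$ and $\Theta$, and let $H_1,\dots,H_r$ represent those classes that are not conjugate in $W$ into $W_J$. For each $i$, let $\pi_i$ be the quotient map that Lemma~\ref{separate} provides for $H_i$, and set
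\[
\Gamma=[W,W]\cap\bigcap_{i=1}^r\pi_i^{-1}\big(\pi_i(W_J)\big).
\]
This is a torsion-free finite-index subgroup of $W$ that contains $\Theta$, and contains no conjugate of any $H_i$. So every subgroup of $\Gamma$ isomorphic to $\Theta$ is conjugate in $W$ into $W_J$, and hence into $\Theta$. It is then conjugate to $\Theta$ itself, since a closed surface group of genus at least $2$ is not isomorphic to a proper subgroup.

Suppose there were a diffeomorphism $\Gamma\bs\Omega_-\to\Gamma\bs\Omega_+$. It would lift to a diffeomorphism $\Theta\bs\Omega_-\to H\bs\Omega_+$ for some subgroup $H<\Gamma$ isomorphic to $\Theta$. We have $H=w\Theta w^{-1}$ for some $w\in W$. As $w$ preserves $\Omega_+$, it induces a diffeomorphism $\Theta\bs\Omega_+\to H\bs\Omega_+$. This contradicts Proposition~\ref{genus}, and the proof is complete.
\end{proof}

\begin{remark}
By Fischer~\cite{Fischer} and \'Swi\k{a}tkowski~\cite{Swiatkowski}, the limit set of the group that Theorem~\ref{nerve} associates to $\Sigma$ is the tree of manifolds built from $\Sigma\#\overline\Sigma$. So for every closed connected $3$-manifold $\Sigma$ that embeds smoothly in $S^4$, this compactum is the limit set of a convex cocompact subgroup of $\Isom(\HH^5)$. All these groups lie in the single cocompact arithmetic lattice that preserves $\Z[\varphi]^6$.
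\end{remark}

\begin{remark}
We leave two questions open. The first is whether Theorem~\ref{main}(\ref{two}) can hold for a group whose limit set is a genuine $3$-sphere, as in~\cite{LM,Douba}. Our obstruction needs a knot that is slice on only one side of $\Sigma$, and for $\Sigma\cong S^3$ such a knot would disprove the smooth Schoenflies conjecture. The second is whether Theorem~\ref{main}(\ref{three}) has an analogue in $\Isom(\HH^d)$ for $d\geq6$. Right-angled reflection groups cannot provide one, since a Gromov-hyperbolic right-angled Coxeter group that is a virtual Poincar\'e duality group has dimension at most $4$~\cite{JS}.
\end{remark}

\end{document}
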